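\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{fullpage,mathtools,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\ii{{\rm i}}
\newcommand\Ex{\mathbb E}
\newcommand\Prob{\mathbb P}
\newcommand\re{\operatorname{Re}}
\newcommand\jt{\langle t\rangle}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{assumption}{Assumption}

\title{Relaxation of the density in generic adiabatic time-dependent density functional theory}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We study the time-dependent Kohn--Sham equations of a molecule, with point nuclei and the unscreened Coulomb interaction, at large times. For a generic local exchange-correlation potential and a generic short-range correction to the external potential, we prove that the density of every solution bounded in the energy space relaxes in time average to the set of stationary densities. One generic pair works for all molecules, and no smallness, symmetry, spectral or Fermi golden rule assumption is made. In particular, the undamped oscillations predicted by linear response die out at every nonzero amplitude. The main obstacle is the long range of the Coulomb potential, which holds slow charge at arbitrarily large distances. We control this charge by a virial estimate for invariant measures, and then show that a moving density has to radiate.
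\end{abstract}
\tableofcontents

\section{Introduction}

In adiabatic time-dependent density functional theory (TDDFT) \cite{KS,RG}, the $N$ electrons of a molecule, taken here without spin, are represented by orbitals $\Psi=(\psi_i)_{i=1}^N$ moving in the field of their own density:
\begin{equation}\label{eq:KS}
\boxed{\ \ii\partial_t\Psi=H[\rho]\Psi,\qquad \rho=\sum_{i=1}^N|\psi_i|^2\ }
\end{equation}
where
\[
H[\rho]=-\tfrac12\Delta+\underbrace{V}_{\text{nuclei}}+\underbrace{W}_{\text{background}}+\underbrace{\rho*\tfrac1{|x|}}_{\text{Hartree}}+\underbrace{g(\rho)}_{\text{exchange-correlation}},\qquad
V=-\sum_k\frac{z_k}{|x-R_k|}.
\]

This equation is mostly used through its linearization at a ground state. Dupuy, Letournel and Levitt \cite{DLL} justified this linear response on bounded time intervals. They also showed that, at weak coupling, excitations embedded in the continuum become resonances. Excitations below the ionization threshold remain Dirac peaks of the response function, and describe oscillations of the density that never stop. The many-body Schr\"odinger equation has such oscillations at any amplitude, since a superposition of two bound states beats forever.

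The nonlinear equation \eqref{eq:KS} is expected to behave differently. An oscillating mean field produces harmonics above the ionization threshold, and the system should radiate until it comes to rest. Komech conjectured that this happens for all finite-energy solutions of \emph{generic} $U(1)$-invariant Hamiltonian equations \cite{CKK}. Lenzmann and Lewin conjectured it for the Hartree model of an atom \cite[Conjecture 1]{LL}.

\medskip
In this paper, for a generic pair $(W,g)$ and for every molecule,
\begin{itemize}
\item we prove that the density of every bounded solution becomes stationary in time average, uniformly with respect to the initial data;
\item we show that every invariant measure is carried by solutions with constant density, which rules out periodic and almost periodic oscillations of any size;
\item we deduce that the Dirac peaks of linear response are absent from the nonlinear dynamics, so that linear response cannot hold uniformly in time when such a peak is excited.
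\end{itemize}
Generic is meant in the sense of Baire. The potential $W$ can be taken arbitrarily small in the Schwartz space, and $g$ arbitrarily close to the Dirac exchange $-(3\rho/\pi)^{1/3}$, or to $0$. Our statement is weaker than the two conjectures in that it concerns the density and holds in time average, like the RAGE theorem of the linear theory \cite{RS}. It gives no rate, and it does not decide the question for a prescribed pair such as $W=0$, $g=0$.

\medskip
For short-range potentials and small solutions, the radiation mechanism is understood under a nonlinear Fermi golden rule \cite{Sigal,TY,SW}. For the Kohn--Sham equations without nuclei, small localized solutions scatter, possibly with a logarithmic phase \cite{PS,KLYY}. The perturbative approach meets a serious obstacle in a molecule. Once some charge has left a neutral molecule, the mean field has an attractive Coulomb tail. This creates infinitely many internal modes, which couple arbitrarily weakly to the continuum.

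For large data, attraction to stationary states is known for models with concentrated or finite-rank nonlinearities, starting with \cite{KK}; see \cite{CKK}. For nonlinear Schr\"odinger equations, one can separate a free wave from a compact or weakly localized part \cite{Tao07,Tao08,LS}, but that part is not identified; see \cite{HJW} for a recent discussion. The closest result with Coulomb forces is that of \cite{LL}, which bounds the time-averaged local charge and kinetic energy of a Hartree atom. To our knowledge, relaxation of large solutions was not known for any equation of the form \eqref{eq:KS} that has bound states.

\medskip
The proof has two parts. We first show that, in a statistically stationary regime, the kinetic energy is integrable outside a space-time cone. As in \cite{LL}, we use a virial inequality in which the Coulomb repulsion has a good sign. The attractive exchange term has the wrong sign. We avoid it by maximizing over the position of the virial weight, a device inspired by Graf's construction in $N$-body scattering \cite{Graf}. A monotonicity argument in the spirit of \cite{Tao07,LM} then shows that the solution is smooth outside the cone.

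In the second part we add a small ripple $\epsilon\cos(K\rho)$ to $g$. If the density moves, the ripple becomes a moving grating. A small bump in $W$ scatters this grating into a wave of energy of order $K$. We detect the wave with a beam solving the linearized equation, and contradict the exterior smoothness.

\medskip
Section \ref{sec:system} describes the model, and Section \ref{sec:results} states the results and reduces them to two propositions. The first is proved in Section \ref{sec:conf}, and the second in Sections \ref{sec:reg} and \ref{sec:rad}. Two technical estimates are in the appendices.

\section{System of study}\label{sec:system}

\subsection{Notation}
We view $\Psi$ as a $\C^N$-valued function, so that $\rho=|\Psi|^2$, and write $u\cdot v=\sum_i u_iv_i$. We set $w=1/|x|$ and $\jt=(1+t^2)^{1/2}$. The ball of radius $R$ centered at $0$ is $B_R$. Let $\chi_0$ be a smooth radial cutoff, equal to $1$ on $B_1$ and supported in $B_2$. Frequency cutoffs in space and in time are
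\[
P_{\le\mu}=\chi_0(D_x/\mu),\qquad Q_{\le\omega}=\chi_0(D_t/\omega),\qquad P_{>\mu}=1-P_{\le\mu},\qquad Q_{>\omega}=1-Q_{\le\omega}.
\]
We write $A\lesssim B$ for $A\le CB$, and $O(K^{-\infty})$ for a quantity that is $O(K^{-k})$ for all $k$.

\subsection{The class of models}
A \emph{molecule} is a potential $V$ as above, with finitely many nuclei. The parameter $p=(W,g)$ ranges over a product $\mathcal W\times\mathcal G$ of real Fr\'echet spaces.

\begin{assumption}[Background potentials]\label{ass:W}
There are continuous embeddings $C_c^\infty(\R^3)\subset\mathcal W\subset L^2+L^\infty$, and the first has dense range.
\end{assumption}
The main example is the Schwartz space. Then $V+W$ has the same singularities and the same Coulomb tail as $V$. The class $L^2+L^\infty_\varepsilon$ used in \cite{DLL} is another example.

\begin{assumption}[Exchange-correlation potentials]\label{ass:g}
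There are continuous embeddings
\[
C_c^\infty(0,\infty)\subset\mathcal G\subset\Big\{g\in C[0,\infty):\ \sup_{s}\frac{|g(s)|}{1+s}<\infty\Big\},
\]
and the first has dense range.
\end{assumption}
For instance, fix $0<\alpha_0<\frac13<\alpha_\infty<\frac23$. Take the functions $g\in C^\infty(0,\infty)$ such that, for every $k$, $s^kg^{(k)}(s)$ is $o(s^{\alpha_0})$ at $0$ and $o(s^{\alpha_\infty})$ at infinity, with the corresponding weighted supremum norms. This space contains the Dirac exchange. Imposing the condition at $0$ for all $\alpha_0>0$ gives a second example, whose elements are smooth at $0$ and satisfy the hypotheses of \cite{DLL}.

\subsection{Solutions and stationary densities}
An \emph{$E$-bounded solution} is a distributional solution of \eqref{eq:KS} such that, at all times,
\begin{equation}\label{eq:bounded}
\|\Psi(t)\|_{H^1}\le E,\qquad \gamma(t):=\sum_i|\psi_i(t)\rangle\langle\psi_i(t)|\le1 .
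\end{equation}
The second condition holds for orthonormal orbitals and survives the loss of charge at infinity. In both examples above the nonlinearity is mass-subcritical, so every orthonormal initial datum in $H^1$ generates a global bounded solution \cite{Caz}.

Since ionization leaves fractional occupation numbers behind, the stationary states we need are mixed. We denote by $\mathcal D$ the set of \emph{stationary densities}, that is, the densities $\rho_\gamma$ of the operators $\gamma$ with
\[
0\le\gamma\le1,\qquad \operatorname{Tr}\gamma\le N,\qquad \operatorname{Tr}(-\Delta\gamma)<\infty,\qquad \boxed{[H[\rho_\gamma],\gamma]=0}.
\]

\subsection{Invariant measures}
Fix integers $N$ and $E$. Let $\mathcal V$ be the compact set of molecules with $E$ nuclei and $|z_k|,|R_k|\le E$, zero charges being allowed. We write $d(x)=\min_k|x-R_k|$. Let $\mathcal X$ be the set of $\Psi\in C(\R;L^2_{\rm loc})$ that satisfy \eqref{eq:bounded}, with the topology of locally uniform convergence. Let $\mathcal X(V,p)\subset\mathcal X$ be the set of solutions on $\R$. An \emph{invariant measure} is a Borel probability measure on $\mathcal X(V,p)$ that is invariant under time translations.

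\begin{lemma}[Compactness]\label{lem:compact}
Let $(V_j,p_j)\to(V,p)$. Any sequence $\Psi_j\in\mathcal X(V_j,p_j)$ has a subsequence converging to an element of $\mathcal X(V,p)$. Any sequence of invariant measures for $(V_j,p_j)$ has a subsequence converging weakly to an invariant measure for $(V,p)$.
\end{lemma}
\begin{proof}
The equation bounds $\partial_t\Psi_j$ in $L^\infty H^{-1}$. Hence a subsequence converges in $C(\R;L^q_{\rm loc})$ for all $q<6$. This is enough to pass to the limit in the local terms. It is also enough for the Hartree term, since the charge outside $B_R$ contributes $O(1/R)$ on compact sets. The second claim follows from the first and Prokhorov's theorem.
\end{proof}

\section{Main results}\label{sec:results}

\subsection{Relaxation of the density}
\begin{theorem}[Relaxation]\label{th:main}
Under Assumptions \ref{ass:W} and \ref{ass:g}, there is a dense $G_\delta$ set $\mathcal R\subset\mathcal W\times\mathcal G$ with the following property. For $(W,g)\in\mathcal R$, for every molecule $V$, and for all $N,E,R,\tau>0$,
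\begin{equation}\label{eq:main}
\boxed{\ \lim_{T\to\infty}\ \sup_\Psi\ \frac1T\int_0^T\Big(\max_{0\le s\le\tau}\|\rho(t+s)-\rho(t)\|_{L^1(B_R)}+\inf_{\rho_*\in\mathcal D}\|\rho(t)-\rho_*\|_{L^1(B_R)}\Big)dt=0\ }
\end{equation}
where the supremum is over all $E$-bounded solutions on $[0,\infty)$.
\end{theorem}
Because of the supremum, $[0,T]$ can be replaced by any window of length $T$. The theorem is a consequence of the following rigidity statement.

\begin{theorem}[Invariant measures]\label{th:measures}
The set $\mathcal R$ can be chosen so that, for $p\in\mathcal R$, all $N,E$ and all $V\in\mathcal V$, every invariant measure is carried by solutions whose density does not depend on time.
\end{theorem}

\subsection{Linear response at large times}
\begin{corollary}[Absence of Dirac peaks]\label{cor:peaks}
Let $(W,g)\in\mathcal R$. For every bounded solution and every $\omega\neq0$,
\[
\frac1T\int_0^Te^{\ii\omega t}\rho(t)\,dt\longrightarrow0\quad\text{in }L^1_{\rm loc}.
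\]
In particular, if $\rho$ is periodic or almost periodic in time with values in $L^1_{\rm loc}$, it is constant.
\end{corollary}
\begin{proof}
Take $s=\pi/|\omega|$. Then $2\int_0^Te^{\ii\omega t}\rho(t)dt=\int_0^Te^{\ii\omega t}(\rho(t)-\rho(t+s))dt+O(1)$, and \eqref{eq:main} applies. An almost periodic function whose Fourier--Bohr coefficients vanish for $\omega\ne0$ is constant.
\end{proof}

Consider a ground state with density $\rho_0$, driven by a pulse $\varepsilon f(t)V_P$ of finite duration. Let $\rho_\varepsilon$ be the resulting density and $\rho^{(1)}$ the linear response. By \cite[Theorem 1]{DLL}, $\rho_\varepsilon-\rho_0-\varepsilon\rho^{(1)}=O(\varepsilon^2)$ on bounded time intervals. Suppose the pulse excites a Dirac peak at $\omega\ne0$, in the sense that $T^{-1}\int_0^Te^{\ii\omega t}\rho^{(1)}dt\to\varrho_\omega\neq0$ in $L^1(B_R)$. For $(W,g)\in\mathcal R$, Corollary \ref{cor:peaks} gives, for every $\varepsilon>0$,
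\[
\limsup_{t\to\infty}\|\rho_\varepsilon(t)-\rho_0-\varepsilon\rho^{(1)}(t)\|_{L^1(B_R)}\ \ge\ \varepsilon\|\varrho_\omega\|_{L^1(B_R)} .
\]
The error is therefore eventually as large as the response itself.

\subsection{Reduction to compactly supported parameters}
Fix $N,E$. Let $0<\eta<1$ and $L>E+1$ satisfy
\begin{equation}\label{eq:Leta}
\eta\,|B_L|>E^2 .
\end{equation}
Let $\mathcal P$ be the Fr\'echet space of smooth pairs $(W,g)$ with $\operatorname{supp}W\subset\overline{B_L}$ and $\operatorname{supp}g\subset[\eta,1/\eta]$. For $p\in\mathcal P$ the equation is well-posed in $H^1$ and in $H^2$ \cite{Caz}. In particular, solutions are continuous in $H^1$ and satisfy the usual virial identities.

For an integer $n\ge2L$, let $\Omega_n=\{(t,x):|x|>n\jt\}$. We say that $\Psi$ is \emph{$n$-confined} if
\begin{equation}\label{eq:confined}
\|\Psi\|_{L^\infty(\R\times\R^3)}\le n,\qquad \rho\le\eta\ \text{ on }\Omega_n,\qquad \iint_{\Omega_n}|\nabla\Psi|^2\,dx\,dt\le n .
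\end{equation}
These conditions are closed in $\mathcal X$. We say that $\Psi$ is \emph{confined} if it is $n$-confined for some $n$. This property is invariant under time translations.

\begin{proposition}[Confinement]\label{prop:conf}
Let $p\in\mathcal P$ and $V\in\mathcal V$. Under any invariant measure, almost every solution is confined.
\end{proposition}

\begin{proposition}[Rigidity]\label{prop:rigid}
For $p$ in a dense subset of $\mathcal P$ and for every $V\in\mathcal V$, all confined solutions satisfy $\partial_t\rho=0$ on the set $\{|x|<L,\ \eta<\rho<1/\eta\}$.
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:measures}]
Fix $N,E$, a function $\varphi\in C_c(\R^3)$, a time $s$ and an integer $k$. The set
\[
\mathcal C_k=\Big\{\Psi\in\mathcal X:\ \Big|\int\varphi\,(\rho(s)-\rho(0))\Big|\ge1/k\Big\}
\]
is closed. Let $\mathcal U$ be the set of $p$ such that $\Prob(\mathcal C_k)<1/k$ for all $V\in\mathcal V$ and all invariant measures $\Prob$. It is open by Lemma \ref{lem:compact}.

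We claim that $\mathcal U$ is dense. A nonempty open subset of $\mathcal W\times\mathcal G$ contains a pair of test functions. It therefore meets $\mathcal P$ in a nonempty open subset of $\mathcal P$, as soon as $\eta$ is small and $L$ is large. We may assume \eqref{eq:Leta} and $\operatorname{supp}\varphi\subset B_L$. Choose in this set a parameter given by Proposition \ref{prop:rigid}. By Proposition \ref{prop:conf}, under any invariant measure, $\tilde\rho=\min(\max(\rho,\eta),1/\eta)$ is almost surely independent of time on $B_L$. Since $|\rho-\tilde\rho|\le\eta+\eta^2\rho^3$ and $\|\rho\|_3\lesssim E^2$, we get $\Prob(\mathcal C_k)=0$ if $\eta$ is small enough.

Let $\mathcal R$ be the intersection of the sets $\mathcal U$ over all integers $N,E,k$, all rational $s$, and all $\varphi$ in a countable dense family. Since $\mathcal C_k$ increases with $k$, all the $\mathcal C_k$ are null sets when $p\in\mathcal R$.
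\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
We may assume that $E$ is an integer and that $V\in\mathcal V$. The integrand of \eqref{eq:main} at $t=0$ defines a bounded continuous function $F$ on $\mathcal X$. Suppose that the averages stay above $\delta>0$ for some solutions $\Psi_j$ and times $T_j\to\infty$. Extend $\Psi_j$ by $\Psi_j(0)$ for $t<0$. As in Lemma \ref{lem:compact}, a subsequence of the measures $T_j^{-1}\int_0^{T_j}\delta_{\Psi_j(t+\cdot)}dt$ converges to an invariant measure $\Prob$ on $\mathcal X(V,p)$, and $\int F\,d\Prob\ge\delta$.

By Theorem \ref{th:measures}, $\rho$ is almost surely constant in time. Then $H=H[\rho]$ is a fixed self-adjoint operator and $\gamma(t)=e^{-\ii tH}\gamma(0)e^{\ii tH}$. By the mean ergodic theorem in the Hilbert--Schmidt class, the time averages of $\gamma(t)$ converge to an operator $\bar\gamma$ commuting with $H$. Their kinetic energy is bounded, so their densities, all equal to $\rho$, converge locally to $\rho_{\bar\gamma}$. Hence $\rho\in\mathcal D$, and $F=0$ almost surely. This is a contradiction.
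\end{proof}

\section{Confinement}\label{sec:conf}
We prove Proposition \ref{prop:conf}. Fix $p\in\mathcal P$, $V\in\mathcal V$ and an invariant measure, with expectation $\Ex$. We use the following lemma, proved in Appendix \ref{app:holder}.

\begin{lemma}[H\"older bound]\label{lem:holder}
There is a constant $C$ such that $\|\Psi(0)\|_{C^{1/4}}\le C$ for every $\Psi\in\mathcal X(V,p)$ satisfying $\liminf_{T\to+\infty}\|\Psi(T)\|_{L^2(|x|>\sqrt T)}=0$.
\end{lemma}

By invariance, $\Ex\int_{|x|>\sqrt T}\rho(T)=\Ex\int_{|x|>\sqrt T}\rho(0)\to0$. So the hypothesis holds almost surely, by Fatou's lemma. By invariance again, the H\"older bound holds almost surely at all times. This gives the first condition in \eqref{eq:confined}. It also gives a deterministic $\kappa>0$ such that
\begin{equation}\label{eq:kappa}
\int_{|x'-x|<1}\rho(t,x')\,dx'\le9\kappa\quad\Longrightarrow\quad\rho(t,x)\le\eta .
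\end{equation}

\subsection{A virial identity on slabs}
Let $a\in C^\infty(\R)$ vanish on $(-\infty,0]$, with $a''>0$ on $(0,1)$ and $a'=1$ on $[1,\infty)$. For a unit vector $e$, for $R\ge2L$ and $b\in\R$, set
\[
y=\frac{x\cdot e-b}{R},\qquad a_b(x)=R\,a(y),\qquad \mathcal M_b=\int\nabla a_b\cdot\operatorname{Im}(\overline\Psi\cdot\nabla\Psi).
\]
For $b\ge R$, the weight vanishes near the nuclei and on $\operatorname{supp}W$. The virial identity is $\dot{\mathcal M}_b=D_b$, with
\begin{align*}
D_b={}&\frac1R\int a''(y)\big(|\partial_e\Psi|^2+\Pi(\rho)\big)-\frac1{4R^3}\int a''''(y)\rho-\int a'(y)\,\partial_eV\,\rho\\
&+\frac12\iint\big(\nabla a_b(x)-\nabla a_b(x')\big)\cdot\frac{x-x'}{|x-x'|^3}\,\rho(x)\rho(x').
\end{align*}
Here $\Pi(s)=\int_0^srg'(r)dr$ vanishes for $s\le\eta$. The last term is nonnegative because $a_b$ is convex. Both $\mathcal M_b$ and $D_b$ are bounded, so $\Ex D_b=0$ for each fixed $b\ge R$. The difficulty is the pressure $\Pi(\rho)$, which may be negative. We therefore let $b$ depend on the solution.

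\subsection{Choice of the slab}
Let $\Lambda=1+E^2/\kappa$ and
\[
\Phi_t(b)=\int(a_b-a_R)\rho(t)-\frac{\kappa}{2R}(b-\Lambda R)^2,\qquad A(t)=\max_{b\in\R}\Phi_t(b).
\]
Let $b_*$ be the largest maximizer at $t=0$. The first-order condition reads
\begin{equation}\label{eq:bstar}
b_*=\Lambda R-\frac R\kappa\int a'(y)\rho(0)\in[R,\Lambda R],
\end{equation}
where from now on $y$ is computed with $b=b_*$. In particular $A$ is bounded.

We have $a(y+3)+a(y-3)-2a(y)\ge1$ for $y\in[-1,2]$, and this quantity is nonnegative everywhere. The inequality $\Phi_0(b_*+3R)+\Phi_0(b_*-3R)\le2\Phi_0(b_*)$ thus shows that the slab $-1\le y\le2$ contains a charge at most $9\kappa$. By \eqref{eq:kappa}, $\Pi(\rho(0))=0$ on the support of $a''(y)$.

Next, for $s>0$,
\[
A(s)+A(-s)-2A(0)\ \ge\ \Phi_s(b_*)+\Phi_{-s}(b_*)-2\Phi_0(b_*)=\int_{-s}^s(s-|t|)\,(D_{b_*}-D_R)(t)\,dt .
\]
The left side has expectation zero. We take expectations, divide by $s^2$ and let $s\to0$, to get $\Ex D_{b_*}(0)\le0$. Therefore, at $t=0$,
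\begin{equation}\label{eq:slab}
\Ex\int a''(y)|\partial_e\Psi|^2\ \lesssim\ R^{-2}+R\,\Ex\int_{|x|\ge R}\frac{\rho}{|x|^2},
\end{equation}
uniformly in $R$ and $e$.

\subsection{Kinetic energy outside a cone}
Let $r(t)$ be the smallest $r\ge2L$ such that $\int_{|x|>r}\rho(t)\le\kappa/4$. If $R\ge r(0)$, then \eqref{eq:bstar} gives $b_*\ge\Lambda R-R/4$. Hence $a''(y)\ge c>0$ whenever $x\cdot e/R\in[\Lambda+\frac14,\Lambda+\frac12]$.

We integrate \eqref{eq:slab} over $R\in[2L,\infty)$. The right side is integrable, since $\int_0^{|x|}R\,dR=|x|^2/2$. We find
\[
\Ex\int_{x\cdot e\ge(\Lambda+1)r(0)}(x\cdot e)\,|\partial_e\Psi(0)|^2\lesssim1 .
\]
Averaging over $e$ gives, with $C_1=2(\Lambda+1)$,
\[
\Ex\int_{|x|\ge C_1r(0)}|x|\,|\nabla\Psi(0)|^2<\infty .
\]
By invariance and Fubini's theorem,
\begin{equation}\label{eq:cone}
\Ex\int_\R dt\int_{|x|\ge\max(C_1r(t),|t|)}|\nabla\Psi(t)|^2=2\,\Ex\int_{|x|\ge C_1r(0)}|x|\,|\nabla\Psi(0)|^2<\infty .
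\end{equation}
Finally, the continuity equation gives $|\frac d{dt}\int\chi_0(x/\ell)\rho|\lesssim E^2/\ell$. Taking $\ell$ to be a large multiple of $\jt$, we obtain $r(t)\le C(\Psi)\jt$. For $n$ large, depending on $\Psi$, the second condition in \eqref{eq:confined} now follows from \eqref{eq:kappa}, and the third from \eqref{eq:cone}. This proves Proposition \ref{prop:conf}.\qed

\section{Regularity of confined solutions}\label{sec:reg}
In this section $p\in\mathcal P$, $V\in\mathcal V$, and $\Psi$ is an $n$-confined solution. The constants may depend on $N,E,L,\eta,n$. They do not depend on $V$ or $\Psi$, and their dependence on $p$ is stated explicitly.

\subsection{Regularity outside the cone}
\begin{lemma}\label{lem:ext}
For every $k$, $\sup_t\|\Psi(t)\|_{H^k(|x|>2n\jt)}\le C_k$, with $C_k$ independent of $p$.
\end{lemma}
\begin{proof}
On $\Omega_n$ we have $W=g(\rho)=0$. Call \emph{admissible} a smooth function $\chi$, bounded with all its derivatives, whose support does not meet $\overline{B_n}$. Write $\chi^t=\chi(x/\jt)$. We prove by induction on $j$ that, for all admissible $\chi$ and all $\lambda\ge1$,
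\begin{equation}\label{eq:Ij}
\sup_t\|P_{>\lambda}(\chi^t\Psi(t))\|_2\lesssim\lambda^{-j}.
\end{equation}
This is clear for $j=1$. Assume it for some $j$, and let $\delta>0$.

\emph{The localized equation.} Let $0\le\chi\le1$ vanish on $B_{n+\delta}$ and be equal to $1$ outside $B_{n+2\delta}$. Set $u=\chi^t\Psi$ and $f(t)=\|\nabla u(t)\|_2^2+\jt^{-2}$. By \eqref{eq:confined}, $\|f\|_{L^1(\R)}\lesssim1$. The nuclei and the charge $(1-(\chi^t)^2)\rho$ lie in $|x|\le(n+2\delta)\jt$. Let $U_1$ be the potential they generate through the kernel $(1-\chi_0(2x/\delta\jt))/|x|$. Then
\[
\ii\partial_tu=-\tfrac12\Delta u+Uu+r,\qquad U=w*|u|^2+U_1,\qquad\|\nabla^kU_1\|_\infty\lesssim\jt^{-1-k},
\]
where $r$ is bounded in $L^2$ and supported in $|x|\le(n+3\delta)\jt$.

\emph{A commutator estimate.} Let $q\in C_c^\infty(0,\infty)$, let $e$ be a unit vector, and set $q_\lambda=q(e\cdot D/\lambda)$. Take $\mu=c\lambda$, with $c$ small depending on $q$. Then $[q_\lambda,P_{\le\mu}U]u=[q_\lambda,P_{\le\mu}U]P_{>\mu}u$. This has $L^2$ norm $\lesssim\lambda^{-1}\|\nabla U\|_\infty\|P_{>\mu}u\|_2$, and $\|\nabla U\|_\infty\lesssim f$ by Hardy's inequality. For the high frequencies of $U$, we have $\|P_{>\mu}U_1\|_\infty\lesssim(\mu\jt)^{-k}$ for all $k$, and
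\[
\|P_{>\mu}(w*|u|^2)\|_3\lesssim\mu^{-1}\|P_{>\mu}|u|^2\|_{3/2}\lesssim\mu^{-1}\|u\|_6\|P_{>\mu/4}u\|_2 .
\]
Since $\|u\|_6^2\lesssim f$, the induction hypothesis gives
\begin{equation}\label{eq:comm}
\|[q_\lambda,U]u\|_2\lesssim f(t)\,\lambda^{-1-j}.
\end{equation}

\emph{Monotonicity.} Let $\Theta_0$ increase from $0$ to $1$, with $\Theta_0'=\beta_0^2$ and $\beta_0\in C_c^\infty(n+4\delta,n+5\delta)$. Set $\Theta=\Theta_0(x\cdot e/\jt)$ and $\beta=\jt^{-1/2}\beta_0(x\cdot e/\jt)$, so that $\partial_e\Theta=\beta^2$ and $\partial_t\Theta\ge-(n+5\delta)\beta^2$. The quantity $\mathcal I(t)=\int\Theta|q_\lambda u|^2$ satisfies
\[
\dot{\mathcal I}\ \ge\ \big\langle\beta q_\lambda u,\,(e\cdot D-n-5\delta)\,\beta q_\lambda u\big\rangle-2\mathcal I^{1/2}\big(\|[q_\lambda,U]u\|_2+\|\Theta^{1/2}q_\lambda r\|_2\big).
\]
The function $\beta$ varies on the scale $\jt$. Hence $\beta q_\lambda u$ has frequencies $e\cdot\xi\ge c\lambda$ up to an error $O((\lambda\jt)^{-\infty})$. For large $\lambda$, the first term is thus bounded below by $-O((\lambda\jt)^{-\infty})$. The supports of $r$ and $\Theta$ are at distance at least $\delta\jt$ in the direction $e$, so $\|\Theta^{1/2}q_\lambda r\|_2=O((\lambda\jt)^{-\infty})$.

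Moreover $\mathcal I\lesssim f$, so $\liminf_{t\to+\infty}\mathcal I=0$. Integrating from $t$ to $+\infty$ and using \eqref{eq:comm}, we obtain
\[
\sup_t\mathcal I\lesssim\lambda^{-1-j}\sup_t\mathcal I^{1/2}+O(\lambda^{-\infty}),\qquad\text{hence}\qquad\sup_t\mathcal I^{1/2}\lesssim\lambda^{-1-j}.
\]
The time reversal $\Psi\mapsto\overline\Psi(-t)$ gives the same bound for $q(-e\cdot D/\lambda)$.

\emph{Conclusion.} Let $\chi_1$ be admissible and supported in $\{y\cdot e\ge n+6\delta\}$. If $\tilde q=1$ near $\operatorname{supp}q$, then $q_\lambda(\chi_1^t\Psi)=q_\lambda\chi_1^t\tilde q_\lambda u+O(\lambda^{-\infty})$. Summing over dyadic $\lambda$ and both signs, we get $\|1_{|e\cdot D|\ge\lambda}\,\chi_1^t\Psi\|_2\lesssim\lambda^{-1-j}$. For $\delta$ small, any admissible function is a finite sum of admissible functions, each supported in the intersection of three such half-spaces with linearly independent normals. This proves \eqref{eq:Ij} for $j+1$.
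\end{proof}

\subsection{Regularity in time}
Let $B=B_{6n}$. For $|t|\le2$, Lemma \ref{lem:ext} bounds $\Psi(t)$ in every $H^k(\R^3\setminus B)$. We write
\[
H_0=-\tfrac12\Delta+V+W,\qquad\mathcal N(u)=\big(w*|u|^2+g(|u|^2)\big)u,\qquad Y=L^2\cap L^\infty .
\]
We have $\|w*(u_1\cdot u_2)\|_\infty\lesssim\|u_1\|_Y\|u_2\|_2$. So $\mathcal N$ is smooth on $Y$, with derivatives bounded on bounded sets. It is also Lipschitz for the $L^2$ norm on bounded subsets of $Y$. The following estimate is proved in Appendix \ref{app:res}.

\begin{lemma}\label{lem:res}
There is $\tau_0$ such that, for real $\tau$ with $|\tau|\ge\tau_0$, for $u\in H^2$ and for all $k\ge1$,
\[
|\tau|^{1/2}\|u\|_2\le C\|(\tau-H_0)u\|_2+C_k|\tau|^{-k}\|u\|_{H^{2k+2}(\R^3\setminus B)} .
\]
The constants and $\tau_0$ depend on $p$ only through $\|W\|_\infty$.
\end{lemma}

\begin{lemma}\label{lem:time}
Let $u$ solve $(\ii\partial_t-H_0)u=\mathcal N(u)+S$ on an open interval $J\subset(-2,2)$. Assume that $u(t)$ is bounded in $H^1\cap L^\infty$ and in every $H^k(\R^3\setminus B)$, uniformly on $J$. Then, for $\chi\in C_c^\infty(J)$, $j\ge0$ and $\omega\ge1$,
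\[
\|Q_{>\omega}(\chi u)\|_{L^2H^2}\le C\big(\omega^{-j}+\|S\|_{H^{1/2}(J;L^2)}\big).
\]
The constant depends on $j$, $\chi$, the bounds on $u$, $\|W\|_\infty$, and finitely many derivatives of $g$, whose number depends only on $j$.
\end{lemma}
\begin{proof}
Let $\mathsf s$ be the norm of $S$, and set $A_\chi(\omega)=\|1_{|D_t|\ge\omega}(\chi u)\|_{L^2L^2}$. We have $(\ii\partial_t-H_0)(\chi u)=F+\chi S$, with $F=\chi\mathcal N(u)+\ii\chi'u$.

Let $\tilde\chi\in C_c^\infty(J)$ equal $1$ near $\operatorname{supp}\chi$, and let $\frac34\le\theta<1$. Replace $u$ in $F$ by $Q_{\le\omega^\theta}(\tilde\chi u)$. By the Lipschitz property, this changes $F$ by $O(A_{\tilde\chi}(\omega^\theta))$ in $L^2L^2$. The $l$-th time derivative of the modified $F$ is $O(\omega^{\theta l})$. Taking $l\ge k/(1-\theta)$, we get
\begin{equation}\label{eq:para}
\|1_{|D_t|\ge\omega}F\|_{L^2L^2}\lesssim A_{\tilde\chi}(\omega^\theta)+\omega^{-k}.
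\end{equation}
We take the Fourier transform in time and apply Lemma \ref{lem:res}:
\[
A_\chi(\omega)\lesssim\omega^{-1/2}\big(A_{\tilde\chi}(\omega^\theta)+\omega^{-k}+\mathsf s\,\omega^{-1/2}\big).
\]
Suppose that $A_\chi(\omega)\lesssim\omega^{-j}+\mathsf s\,\omega^{-1}$ for all $\chi$, which is true for $j=0$. Choosing $\theta$ with $(1-\theta)j\le\frac14$, we obtain the same bound with $j+\frac14$ in place of $j$. It therefore holds for every $j$.

Finally, $\|v\|_{H^2}\lesssim\|(\tau-H_0)v\|_2+\langle\tau\rangle\|v\|_2$. By Lemma \ref{lem:res}, the $H^2$ norm of $\widehat{\chi u}(\tau)$ is then bounded by $|\tau|^{1/2}\|\widehat F(\tau)+\widehat{\chi S}(\tau)\|_2$, up to a rapidly decreasing term. The source $\chi S$ contributes $O(\mathsf s)$ in total. By \eqref{eq:para} with $\theta=\frac34$, the contribution of $F$ on the shell $|\tau|\sim\omega'$ is $O(\omega'^{\,1/2-3j/4}+\mathsf s\,\omega'^{\,-1/4})$. We sum over dyadic $\omega'\ge\omega$ and use that $j$ is arbitrary.
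\end{proof}

\begin{corollary}\label{cor:smooth}
For each $m$, $\Psi$ is bounded in $C^m([-1,1];H^2)$ in terms of $\|W\|_\infty$ and finitely many derivatives of $g$. It is bounded in $C^m$ on $[-1,1]\times\{|x|\le1/c,\ d(x)\ge c\}$ in terms of $c>0$ and finitely many derivatives of $W$ and $g$. In both cases the number of derivatives depends only on $m$.
\end{corollary}
\begin{proof}
The first claim is Lemma \ref{lem:time} with $S=0$. The second follows by interior elliptic regularity, applied to the time derivatives of the system
\begin{equation}\label{eq:elliptic}
\tfrac12\Delta\Psi=-\ii\partial_t\Psi+\big(V+W+U_H+g(\rho)\big)\Psi,\qquad\Delta U_H=-4\pi\rho,
\end{equation}
where $U_H=w*\rho$.
\end{proof}

\section{Radiation by a moving density}\label{sec:rad}
We prove Proposition \ref{prop:rigid}, by covering the parameters where its conclusion fails with countably many closed sets of empty interior.

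\subsection{The exceptional sets}
Let $n\ge2L$ and $x_0\in\mathbb Q^3\cap B_L$. Let $I$ be an open interval with rational endpoints and closure in $(\eta,1/\eta)$, and let $I'$ be its closed middle third. We denote by $\Sigma(n,x_0,I)$ the set of $p\in\mathcal P$ for which there exist $V\in\mathcal V$ and an $n$-confined solution such that
\begin{gather}
\rho(0,x_0)\in I',\qquad|\partial_t\rho(0,x_0)|\ge1/n,\label{eq:S1}\\
\rho(0,x)\in I\quad\Longrightarrow\quad d(x)\ge1/n\ \text{ and }\ |\nabla\rho(0,x)|\ge1/n .\label{eq:S2}
\end{gather}

\begin{lemma}\label{lem:cover}
The sets $\Sigma(n,x_0,I)$ are closed. If $p$ belongs to none of them, the conclusion of Proposition \ref{prop:rigid} holds for $p$.
\end{lemma}
\begin{proof}
Closedness follows from Lemma \ref{lem:compact} and Corollary \ref{cor:smooth}. Indeed, along a convergent sequence of $n$-confined solutions, $\rho$ and $\partial_t\rho$ converge locally uniformly, and $\nabla\rho$ does so away from the limiting nuclei. Condition \eqref{eq:S2} passes to the limit because $I$ is open.

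Suppose that, for some confined solution, the open set
\[
O=\{(t,x):\ |x|<L,\ \eta<\rho<1/\eta,\ \partial_t\rho\ne0\}
\]
is not empty. If $\nabla\rho$ vanished on $O$ away from the nuclei, then $\rho$ and $\partial_t\rho$ would be locally constant in $x$ on $O$. A nonempty time slice of $O$ would be open and closed in $B_L$, hence equal to $B_L$. This contradicts \eqref{eq:Leta}.

After a time translation, $O$ therefore contains a point $(0,x_1)$ with $d(x_1)>0$ and $\nabla\rho(0,x_1)\ne0$. Near $x_1$, the values of $\rho(0,\cdot)$ fill an interval. By Sard's theorem we can move $x_1$ so that $s_0=\rho(0,x_1)$ is a regular value of $\rho(0,\cdot)$ that is not attained at a nucleus. The set $\{\rho(0,\cdot)>\eta\}$ is bounded. So \eqref{eq:S2} holds for a small interval $I$ around $s_0$ and for $n$ large. We choose $I$ with $s_0$ in the interior of $I'$. Then \eqref{eq:S1} holds for a rational $x_0$ close to $x_1$ and for $n$ large.
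\end{proof}

By Baire's theorem, it remains to prove the following.
\begin{proposition}\label{prop:nowhere}
The set $\Sigma=\Sigma(n,x_0,I)$ has empty interior in $\mathcal P$.
\end{proposition}

\subsection{The perturbation}
Fix $p=(W,g)\in\mathcal P$. Let $\zeta\in C_c^\infty(I)$ equal $1$ near $I'$, and let $\delta_1\in C_c^\infty(\R^3)$ have integral $1$. For large $K$, set
\begin{equation}\label{eq:pert}
\boxed{\ W_K=W+\sigma\delta_K,\qquad g_K(s)=g(s)+\epsilon\,\zeta(s)\cos(Ks)\ }
\end{equation}
where
\[
\delta_K(x)=K^6\delta_1(K^2(x-x_0)),\qquad\sigma=K^{-M_1},\qquad\epsilon=K^{-M_2}.
\]
Given a neighborhood of $p$, the pair $(W_K,g_K)$ belongs to it for large $K$, provided that $M_1$ and $M_2$ are large. We first choose $M_1$ large, and then $M_2\ge M_1+2$ large depending on $M_1$.

Suppose that $(W_K,g_K)\in\Sigma$ along a sequence $K\to\infty$. Let $V$ and $\Psi$ be the corresponding molecule and solution. We may assume that the positions of the nuclei converge. All constants below are independent of $K$. By Corollary \ref{cor:smooth}:
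\begin{itemize}
\item $\Psi$ is bounded in $C^{10}$ for $|t|\le1$, on compact sets away from the limiting nuclei;
\item $\Psi$ is bounded in $C^m([-1,1];H^2)$, and $g_K$ in $C^m$, where $m$ can be made as large as needed in terms of $M_1$ by the choice of $M_2$.
\end{itemize}
By \eqref{eq:S2}, there is $t_1>0$ such that, for $|t|\le t_1$,
\begin{equation}\label{eq:noncrit}
\rho(t,x)\text{ close to }\operatorname{supp}\zeta\quad\Longrightarrow\quad|x|\le n,\quad d(x)\ge\frac1n,\quad|\nabla\rho(t,x)|\ge\frac1{2n}.
\end{equation}
From now on $H_0$ contains $W_K$, while $\mathcal N$ is built with the unperturbed $g$. The equation reads
\begin{equation}\label{eq:withS}
(\ii\partial_t-H_0)\Psi-\mathcal N(\Psi)=S,\qquad S=\epsilon\,\zeta(\rho)\cos(K\rho)\Psi .
\end{equation}
We will construct a test function $\phi$ for which \eqref{eq:withS} gives $\re\iint\overline\phi\cdot S=O(\epsilon\sigma K^{-7/4})$. A direct computation will show that this integral is of size $\epsilon\sigma K^{-3/2}$.

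\subsection{High frequencies in time and in space}
\begin{lemma}\label{lem:v}
For $|t|\le t_1/2$, we have $\Psi=\Psi^\flat+v$, where
\[
\|\partial_t^l\Psi^\flat\|_{L^\infty H^2}\le C_lK^{l/4}\quad\text{for all }l,\qquad\|v\|_{L^2Y}\lesssim\epsilon K^{-3/2}.
\]
Moreover, $v(t)$ is bounded in every $H^k(\R^3\setminus B)$.
\end{lemma}
\begin{proof}
For an amplitude $b$,
\[
(\ii\partial_t+\tfrac12\Delta)(e^{\pm\ii K\rho}b)=e^{\pm\ii K\rho}\big(-\tfrac12K^2|\nabla\rho|^2+K\,T_\pm+\ii\partial_t+\tfrac12\Delta\big)b,
\]
where $T_\pm=\mp\partial_t\rho\pm\ii\nabla\rho\cdot\nabla\pm\frac\ii2\Delta\rho$. In view of \eqref{eq:noncrit}, we can define
\[
b_2=-\frac{\zeta(\rho)\Psi}{|\nabla\rho|^2},\qquad b_3^\pm=\frac{2T_\pm b_2}{|\nabla\rho|^2},\qquad v_0=\epsilon\sum_\pm e^{\pm\ii K\rho}\big(K^{-2}b_2+K^{-3}b_3^\pm\big).
\]
The function $v_0$ is supported in $B$, away from the nuclei. Both $v_0$ and $(\ii\partial_t+\frac12\Delta)v_0-S$ are $O(\epsilon K^{-2})$ in $Y$, and their time derivatives are $O(\epsilon K^{-1})$. Hence $u=\Psi-v_0$ is bounded in $H^2$ and solves
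\[
(\ii\partial_t-H_0)u=\mathcal N(u)+S_1,\qquad\|\partial_t^lS_1\|_{L^\infty L^2}\lesssim\epsilon K^{l-2}\quad(l=0,1).
\]
By interpolation, $\|S_1\|_{H^{1/2}L^2}\lesssim\epsilon K^{-3/2}$. Let $\chi\in C_c^\infty(-t_1,t_1)$ equal $1$ for $|t|\le t_1/2$, and set $\Psi^\flat=Q_{\le K^{1/4}}(\chi u)$. Then $v=v_0+Q_{>K^{1/4}}(\chi u)$. We conclude by Lemma \ref{lem:time} with $j=4M_2+6$. Its constant involves only the fixed function $g$.
\end{proof}

Let $G_\mu$ be the kernel of $P_{>\mu}\Delta^{-1}$, so that $\widehat G_\mu(\xi)=-(1-\chi_0(\xi/\mu))|\xi|^{-2}$. By scaling,
\[
\||x|^kG_\mu\|_1\lesssim\mu^{-2-k},\qquad\|\nabla G_\mu\|_1\lesssim\mu^{-1}.
\]

\begin{lemma}\label{lem:space}
Let $j=8M_1+8$, and let $\chi\in C_c^\infty(\R^3)$ be supported away from the limiting nuclei. For $|t|\le1$ and $\mu\ge1$,
\begin{equation}\label{eq:L1}
\|P_{>\mu}(\chi\Psi)\|_1+\|P_{>\mu}(\chi U_H)\|_1\lesssim\mu^{-j}+\sigma\mu^{-2}.
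\end{equation}
If $\chi=1$ near $x_0$ and $\mu=K^{9/10}$, then
\begin{equation}\label{eq:cusp}
\big\|P_{>\mu}(\chi\Psi)-2\sigma\Psi(t,x_0)\,G_\mu(\cdot-x_0)\big\|_1\lesssim\sigma\mu^{-3}.
\end{equation}
\end{lemma}
\begin{proof}
Let $u_l=\partial_t^l(\Psi,U_H)$. These functions are bounded in $L^\infty$ for $l\le m$. By \eqref{eq:elliptic},
\begin{equation}\label{eq:ul}
\Delta(\chi u_l)=\big(2\sigma\chi\delta_K\partial_t^l\Psi,\,0\big)+2\operatorname{div}(\nabla\chi\,u_l)+\Gamma_l(x,u_0,\dots,u_{l+1}).
\end{equation}
Here $\Gamma_l$ is supported in $\operatorname{supp}\chi$ and has bounded derivatives up to order $m-l$.

We prove the bound \eqref{eq:L1} for all the $u_l$ and all $\chi$, by induction on the exponent $j'\le j$, starting from $j'=0$. Each step uses one more time derivative. As in \eqref{eq:para}, with $\tilde\chi=1$ near $\operatorname{supp}\chi$,
\[
\|P_{>\mu/2}\Gamma_l\|_1\lesssim\sum_{i\le l+1}\|P_{>\mu^\theta}(\tilde\chi u_i)\|_1+\mu^{-j},
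\]
provided that $m-l\ge j/(1-\theta)$. We convolve \eqref{eq:ul} with $G_\mu$. The three terms on the right contribute respectively
\begin{equation}\label{eq:three}
O(\sigma\mu^{-2}),\qquad O\big(\mu^{-1}(\mu^{-j'}+\sigma\mu^{-2})\big),\qquad O\big(\mu^{-2}(\mu^{-\theta j'}+\sigma\mu^{-2\theta})\big).
\end{equation}
With $\theta=1-1/j$, this gives the bound with exponent $j'+1$. The whole induction only requires $m$ to be large in terms of $j$.

For \eqref{eq:cusp}, we use \eqref{eq:three} with $j'=j$ and $\theta=\frac12$. The last two terms are $O(\sigma\mu^{-3})$. The first is $2\sigma G_\mu*(\delta_K\Psi)$, which differs from $2\sigma\Psi(t,x_0)G_\mu(\cdot-x_0)$ by $O(\sigma K^{-2}\mu^{-1})$ in $L^1$.
\end{proof}

\subsection{A beam for the linearized equation}
The linearization of the left side of \eqref{eq:withS} at $\Psi$ is
\[
\mathcal L\phi=\big(\ii\partial_t-H_0-U_H-g(\rho)\big)\phi-2\Big(g'(\rho)\re(\overline\Psi\cdot\phi)+w*\re(\overline\Psi\cdot\phi)\Big)\Psi .
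\]
As in \cite{DLL}, this operator is only real-linear. It is symmetric for the pairing $(\phi,v)=\re\iint\overline\phi\cdot v\,dx\,dt$.

Fix a unit vector $e$ such that the line $x_0+\R e$ avoids the limiting nuclei. Let $r_0>0$ be small, and let $h\in C_c^\infty(B_{r_0})$ be nonnegative with $h(0)=1$. Fix $s_1$ such that the ball $x_0+se+B_{r_0}$ is disjoint from $\overline B$ for $|s|\ge s_1$. Set
\[
\lambda=\big(2K|\partial_t\rho(0,x_0)|\big)^{1/2},\qquad s=\lambda t,\qquad\varphi=\lambda\,x\cdot e-\tfrac12\lambda^2t+\varphi_0,
\]
with $\varphi_0\in\R$ to be chosen. By \eqref{eq:S1}, $\lambda$ is comparable to $K^{1/2}$. Let $\mu_1=K^{1/8}$. We denote by $\mathcal S$ the class of $K$-dependent functions of $(s,x)$, defined for $|s|\le s_1+1$ and supported in $|x-x_0-se|\le r_0$, whose derivatives of any order $k$ are $O(\mu_1^k)$. We call \emph{tube} the union of these balls. It avoids the nuclei when $r_0$ is small.

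\begin{lemma}\label{lem:beam}
There are $a,b\in\mathcal S$, with
\[
a=h(x-x_0-se)\Psi(0,x_0)+O(K^{-1/4}),\qquad b=O(K^{-1/4}),
\]
such that $\phi_1=e^{\ii\varphi}a+e^{-\ii\varphi}b$ satisfies $|\int\overline{\mathcal L\phi_1}\cdot v\,dx|\lesssim\sigma\|v\|_Y$ for all $v\in Y$ and $|s|\le s_1+1$.
\end{lemma}
\begin{proof}
We first smooth the coefficients. Multiply $\Psi$ and $U_H$ by a space-time cutoff equal to $1$ near $[-\frac12,\frac12]\times\text{tube}$, and apply $Q_{\le\mu_1}P_{\le\mu_1}$. This gives functions $\Psi_\sharp$ and $U_\sharp$ whose derivatives of any order $k$ are $O(\mu_1^k)$. By \eqref{eq:L1} and the bound in $C^m([-1,1];H^2)$,
\begin{equation}\label{eq:sharp}
\|\Psi-\Psi_\sharp\|_{L^1(\rm tube)}+\|U_H-U_\sharp\|_{L^1(\rm tube)}\lesssim\sigma\qquad(|t|\le\tfrac12).
\end{equation}

Next we make the Hartree term local. We have $\varrho:=\re(\overline{\Psi_\sharp}\cdot\phi_1)=\re(e^{\ii\varphi}A)$, with $A=\overline{\Psi_\sharp}\cdot a+\Psi_\sharp\cdot\overline b$. Set
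\[
\tilde\varrho=\re(e^{\ii\varphi}\mathcal TA),\qquad\mathcal T=4\pi\sum_{k=0}^{k_0}\lambda^{-2-2k}(2\ii\lambda\partial_e+\Delta)^k .
\]
For $A\in\mathcal S$, we have $-\Delta\tilde\varrho=4\pi\varrho+O((\mu_1/\lambda)^{k_0+1})$, and all these functions are supported in the tube. Hence $\|w*\varrho-\tilde\varrho\|_\infty\lesssim\sigma$ if $k_0$ is large.

We now solve approximately the local equation
\begin{equation}\label{eq:local}
\big(\ii\partial_t+\tfrac12\Delta-V-W-U_\sharp-g(|\Psi_\sharp|^2)\big)\phi_1-2\big(g'(|\Psi_\sharp|^2)\varrho+\tilde\varrho\big)\Psi_\sharp=0 .
\end{equation}
Note that
\begin{align*}
(\ii\partial_t+\tfrac12\Delta)(e^{\ii\varphi}a)&=e^{\ii\varphi}\big(\ii\lambda(\partial_s+\partial_e)+\tfrac12\Delta\big)a,\\
(\ii\partial_t+\tfrac12\Delta)(e^{-\ii\varphi}b)&=e^{-\ii\varphi}\big(-\lambda^2+\ii\lambda(\partial_s-\partial_e)+\tfrac12\Delta\big)b .
\end{align*}
Collecting the coefficients of $e^{\pm\ii\varphi}$ in \eqref{eq:local} gives a system
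\[
\ii\lambda(\partial_s+\partial_e)a=\mathcal A_+(a,b),\qquad\lambda^2b=\mathcal A_-(a,b).
\]
Here $\mathcal A_+$ and $\mathcal A_-$ are real-linear differential operators that map $\mathcal S^2$ to $\mu_1^2\mathcal S$ and to $\lambda\mu_1\mathcal S$ respectively. We start from $a=h(x-x_0-se)\Psi(0,x_0)$ and $b=0$, and iterate. The first equation is integrated from $s=0$ along $\partial_s+\partial_e$, which preserves $\mathcal S$. Each step gains a factor $\mu_1^2/\lambda=O(K^{-1/4})$. After finitely many steps, \eqref{eq:local} holds up to $O(\sigma)$ in $L^\infty$.

It remains to compare $\mathcal L\phi_1$ with the left side of \eqref{eq:local}. The differences in the local coefficients, including $\sigma\delta_K$, are $O(\sigma)$ in $L^1$ by \eqref{eq:sharp}. They contribute $O(\sigma\|v\|_\infty)$. In the nonlocal term, replacing $\re(\overline\Psi\cdot\phi_1)$ by $\varrho$ costs $O(\sigma)\|w*(|\Psi||v|)\|_\infty\lesssim\sigma\|v\|_Y$. Replacing $w*\varrho$ by $\tilde\varrho$ costs $O(\sigma\|v\|_2)$. Finally, replacing the outer factor $\Psi$ by $\Psi_\sharp$ costs $O(\sigma\|v\|_\infty)$.
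\end{proof}

Let $\phi=\chi_2(\lambda t)\phi_1$, where $\chi_2\in C_c^\infty(-s_1-1,s_1+1)$ equals $1$ on $[-s_1,s_1]$.

\begin{lemma}\label{lem:upper}
We have $(\phi,S)=O(\epsilon\sigma K^{-7/4})$, uniformly in $\varphi_0$.
\end{lemma}
\begin{proof}
By \eqref{eq:withS} and Lemma \ref{lem:v},
\[
S=Z+\mathcal Lv+O(\|v\|_Y^2)\quad\text{in }L^2,\qquad Z=(\ii\partial_t-H_0)\Psi^\flat-\mathcal N(\Psi^\flat).
\]
The quadratic term contributes $O(\epsilon^2)$, which is admissible because $\epsilon\le\sigma K^{-2}$. We have $\|\partial_t^lZ\|_2\lesssim K^{(l+1)/4}$ for all $l$. We integrate by parts in time against $e^{\pm\ii\lambda^2t/2}$. Each integration gains a factor $\mu_1/\lambda$, so $(\phi,Z)=O(K^{-\infty})$.

Next, $(\phi,\mathcal Lv)=(\mathcal L\phi,v)$, and $\mathcal L\phi=\chi_2\mathcal L\phi_1+\ii\lambda\chi_2'\phi_1$. The last term is supported outside $B$, where $v$ is bounded in every $H^k$. Integrating by parts in space against $e^{\pm\ii\lambda x\cdot e}$, we see that it contributes $O(K^{-\infty})$. This is where confinement prevents the wave from escaping. By Lemma \ref{lem:beam}, the first term contributes at most
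\[
C\sigma\int_{|t|\le(s_1+1)/\lambda}\|v(t)\|_Y\,dt\lesssim\sigma\lambda^{-1/2}\,\epsilon K^{-3/2}\lesssim\epsilon\sigma K^{-7/4}.\qedhere
\]
\end{proof}

\subsection{The emitted wave}
\begin{lemma}\label{lem:emission}
Uniformly in $t$ and $\varphi_0$,
\begin{equation}\label{eq:emission}
\boxed{\ \re\int\overline\phi\cdot S\,dx=\frac{4\epsilon\sigma}{K}\left[\frac{\rho}{|\nabla\rho|^2}\,\sin(K\rho)\,\re(\overline\phi\cdot\Psi)\right]_{x=x_0}+o\Big(\frac{\epsilon\sigma}K\Big)\ }
\end{equation}
\end{lemma}
\begin{proof}
Let $\mu=K^{9/10}$, and let $\chi=1$ near the tube. Set
\[
\Psi_1=P_{\le\mu}(\chi\Psi),\qquad\Psi_2=P_{>\mu}(\chi\Psi),\qquad\rho_1=|\Psi_1|^2 .
\]
By the $C^{10}$ bound, $\|\Psi_2\|_{C^1}\lesssim\mu^{-9}$. By Lemma \ref{lem:space}, $\|\Psi_2\|_1\lesssim\sigma\mu^{-2}$, and on the tube
\begin{equation}\label{eq:rho2}
\rho-\rho_1=4\sigma\rho(t,x_0)\,G_\mu(x-x_0)+O_{L^1}(\sigma\mu^{-3}).
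\end{equation}
Since $K^2\|\rho-\rho_1\|_\infty\lesssim1$, Taylor's formula gives, on the tube,
\[
\epsilon^{-1}S=\zeta(\rho_1)\cos(K\rho_1)\Psi_1-K(\rho-\rho_1)\zeta(\rho_1)\sin(K\rho_1)\Psi_1+O_{L^1}(\sigma\mu^{-2}).
\]
The remainder is $o(\sigma/K)$. Let $A=\zeta(\rho_1)\re(\overline\phi\cdot\Psi_1)$.

The first term contributes $\int A\cos(K\rho_1)dx$. On the support of $A$, \eqref{eq:noncrit} gives $|\nabla\rho_1|\ge c>0$. The derivatives of order $k$ of $A$ and of $\nabla\rho_1$ are $O(\mu^k)$. Each integration by parts thus gains $\mu/K$, and the integral is $O(K^{-\infty})$.

In the second term we insert \eqref{eq:rho2}. The error is $O(K\sigma\mu^{-3})=o(\sigma/K)$. We have $|\nabla A|\lesssim\lambda$, and
\[
K\rho_1(x)=K\rho(x_0)+K\nabla\rho(x_0)\cdot(x-x_0)+O\big(K|x-x_0|^2+K\mu^{-9}\big).
\]
Since $G_\mu$ is even,
\[
\int G_\mu(x-x_0)\,A\sin(K\rho_1)\,dx=A(x_0)\sin(K\rho(x_0))\,\widehat G_\mu(K\nabla\rho(x_0))+O(\lambda\mu^{-3}+K\mu^{-4}).
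\]
The error is $o(K^{-2})$. Moreover $K|\nabla\rho(x_0)|\ge2\mu$ for large $K$, so $\widehat G_\mu(K\nabla\rho(x_0))=-K^{-2}|\nabla\rho(x_0)|^{-2}$. Finally, $\zeta(\rho_1)=1$ at $x_0$ on the time support of $\phi$. This gives \eqref{eq:emission}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:nowhere}]
Let $\vartheta(t)=K\rho(0,x_0)+Kt\,\partial_t\rho(0,x_0)$. By the choice of $\lambda$, we can choose $\varphi_0$ so that $\cos\varphi(t,x_0)=\sin\vartheta(t)$ for all $t$. By Lemma \ref{lem:beam}, for $|t|\le(s_1+1)/\lambda$,
\[
\re(\overline\phi\cdot\Psi)(t,x_0)=\rho(0,x_0)\,h(-\lambda te)\sin\vartheta(t)+o(1).
\]
On the support of $h(-\lambda te)$, we have $|K\rho(t,x_0)-\vartheta(t)|\le CKt^2\le C'r_0^2$, with $C'$ independent of $r_0$. We fix $r_0$ so that $C'r_0^2\le\frac14$. Since $|\vartheta'|=\lambda^2/2$ is much larger than $\lambda$,
\[
\int h(-\lambda te)\sin\vartheta(t)\,\sin(K\rho(t,x_0))\,dt\ \ge\ \frac1\lambda\Big(\frac12-\frac14-o(1)\Big)\int h(-se)\,ds .
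\]
At $x_0$, the factor $\rho/|\nabla\rho|^2$ is bounded above and below, and it varies by $o(1)$ on the time support of $\phi$. Integrating \eqref{eq:emission} in time, we obtain
\[
(\phi,S)\ \ge\ c\,\frac{\epsilon\sigma}{K\lambda}\ \ge\ c'\epsilon\sigma K^{-3/2}.
\]
For large $K$ this contradicts Lemma \ref{lem:upper}. So $(W_K,g_K)\notin\Sigma$ for large $K$, and $\Sigma$ contains no neighborhood of $p$.
\end{proof}
This completes the proof of Proposition \ref{prop:rigid}, and hence of Theorems \ref{th:main} and \ref{th:measures}.

\appendix
\section*{Appendices}
\addcontentsline{toc}{section}{Appendices}

\section{The H\"older bound}\label{app:holder}
\begin{proof}[Proof of Lemma \ref{lem:holder}]
Let $q_0\in C_c^\infty(\{\frac12\le|\xi|\le2\})$ be real, let $\lambda\ge1$ and $x_0\in\R^3$. It suffices to show that $|(q_0(D/\lambda)\Psi)(0,x_0)|\lesssim\lambda^{-1/4}$. The estimates below are translation invariant, so we take $x_0=0$.

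Let $\phi(t)=e^{\ii t\Delta/2}q_0(D/\lambda)\delta_0$, let $T=\lambda^{20}$, and let $U$ be the total potential. Then
\begin{equation}\label{eq:duhamel}
|(q_0(D/\lambda)\Psi)(0,0)|\le\int_0^T|\langle\phi(t),U\Psi(t)\rangle|\,dt+|\langle\phi(T),\Psi(T)\rangle| .
\end{equation}
Let $\mathfrak m=\rho-\sum z_k\delta_{R_k}$, a measure of bounded total variation. Set $w_\ell=(1-\chi_0(x/\ell))w$ and $U_\ell=w_\ell*\mathfrak m$.

\emph{The integral.} The dispersive estimate gives $\|\phi(t)\|_q\lesssim\lambda^{3/q}\min(\lambda^2,1/t)^{3/2-3/q}$ for $q\ge2$. By frequency localization, $|\langle\phi,F\rangle|\lesssim\lambda^{-1}\|\phi\|_q\|\nabla F\|_{q'}$.

The function $(U-U_1)\Psi$ is bounded in $W^{1,12/11}$. Indeed, $w-w_1\in L^{12/5}$ and $\nabla(w-w_1)\in L^{4/3}$. Moreover $W$ is a test function, and $g(\rho)\Psi$ is a Lipschitz function of $\Psi$ that vanishes outside a set of measure $E^2/\eta$. With $q=12$, this part contributes
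\[
\lambda^{-3/4}\int_0^\infty\min(\lambda^2,1/t)^{5/4}\,dt\lesssim\lambda^{-1/4}.
\]
The function $U_1\Psi$ is bounded in $W^{1,q'}$ for $2\le q<6$. It contributes $O(\lambda^{-1+3/q}\,T^{3/q-1/2})$, which is $O(\lambda^{-1/4})$ for $q$ close to $6$.

\emph{The boundary term.} We use a phase correction of Dollard type \cite{Dollard}. The function $\psi(t,y)=t^{3/2}e^{-\ii t|y|^2/2}\Psi(t,ty)$ is bounded in $L^2_y$ and solves
\[
\ii\partial_t\psi=-\frac1{2t^2}\Delta_y\psi+U(t,ty)\psi .
\]
The large-time asymptotics of the free propagator give $|\langle\phi(T),\Psi(T)\rangle|\lesssim|Z(T)|+T^{-1}$, where
\[
Z(t)=\int q_0(y/\lambda)\,e^{\ii\Theta(t,y)}\psi(t,y)\,dy,\qquad\Theta(t,y)=\int_T^tU_{s^{4/5}}(s,sy)\,ds .
\]
Since $|\nabla^kU_\ell|\lesssim\ell^{-1-k}$, we have $|\nabla_y\Theta|\lesssim t^{2/5}$ and $|\nabla_y^2\Theta|\lesssim t^{3/5}$. Also $\|U-U_\ell\|_2\lesssim\ell^{1/2}$. Therefore, for $t\ge T$,
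\[
|\dot Z|\lesssim\lambda^{3/2}\,t^{-2}\,t^{4/5}+t^{-3/2}\,t^{2/5}\lesssim\lambda^{3/2}t^{-11/10}.
\]
The integral $Z(t)$ only involves $\Psi(t,x)$ for $|x|\ge\lambda t/2$. So the hypothesis of the lemma gives $\liminf_{t\to\infty}|Z(t)|=0$. Hence $|Z(T)|\lesssim\lambda^{3/2}T^{-1/10}=\lambda^{-1/2}$, and \eqref{eq:duhamel} concludes the proof.
\end{proof}

\section{The high-energy estimate}\label{app:res}
\begin{proof}[Proof of Lemma \ref{lem:res}]
Let $f=(\tau-H_0)u$ and $B^c=\R^3\setminus B$. The potential is bounded on $B^c$, so $|\tau|\|u\|_{L^2(B^c)}\le\|f\|_2+C\|u\|_{H^2(B^c)}$. By interpolation, for any $\delta>0$,
\[
\|u\|_{H^2(B^c)}\le\delta|\tau|\|u\|_{L^2(B^c)}+C_{\delta,k}|\tau|^{-k}\|u\|_{H^{2k+2}(B^c)}.
\]
Taking $\delta$ small, we see that $|\tau|\|u\|_{L^2(B^c)}+\|u\|_{H^2(B^c)}$ is bounded by the right side of the desired inequality. After a cutoff, it is thus enough to prove $|\tau|^{1/2}\|u\|_2\lesssim\|f\|_2$ for $u$ supported in $2B$.

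Let $f_0=(\tau+\frac12\Delta)u$. The operator $\tau+\frac12\Delta$ has a fundamental solution bounded by $1/(2\pi|x|)$, so $\|u\|_\infty\lesssim\|f_0\|_2$. Next,
\[
\re\big\langle(x\cdot\nabla+\tfrac32)u,f_0\big\rangle=-\tfrac12\|\nabla u\|_2^2 .
\]
With Poincar\'e's inequality, this gives $\|\nabla u\|_2\lesssim\|f_0\|_2$. Pairing $f_0$ with $u$ then gives $|\tau|^{1/2}\|u\|_2\lesssim\|f_0\|_2$. Finally,
\[
\|(V+W)u\|_2\le\|V1_{|V|>M}\|_2\|u\|_\infty+(M+\|W\|_\infty)\|u\|_2\le\tfrac12\|f_0\|_2,
\]
if we choose first $M$ and then $\tau_0$ large, uniformly for $V\in\mathcal V$. Hence $\|f_0\|_2\le2\|f\|_2$.
\end{proof}

\end{document}
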